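\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[The cubic Riemann function]{The points of differentiability of the cubic Riemann function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine every point at which the series $\sum_{n\geq1}\sin(2\pi n^{3}x)/n^{3}$ is differentiable. These are the rationals at which the complete cubic exponential sum vanishes; at an irrational point there is not even a finite one-sided derivative. This is the cubic counterpart of the theorems of Hardy and Gerver on Riemann's function. The result holds for arbitrary cubic polynomials as frequencies, and in every higher degree we obtain the same classification for an explicit range of exponents.

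The proof is a lower bound for the wavelet transform in a tangential approach region. It requires square root cancellation in a family of quadratic Weyl sums with no loss at all, which we deduce from a new estimate for the set of divisors of a well distributed sequence. As a by-product, we remove the factor $N^{\varepsilon}$ from Weyl's bound $N^{3/4+\varepsilon}$ for cubic sums.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

This article deals with the behavior at irrational points of Fourier series whose frequencies are the values of a polynomial. We start from the wavelet analysis of Riemann type distributions carried out by Pilipovi\'c and Vindas \cite{PV}, and we pass to the degrees in which no theta function is available.

Write $e(t)=e^{2\pi it}$. To a polynomial $P\in\mathbb{Z}[t]$ of degree $k\geq2$ and a number $s>1$ we attach the \emph{Riemann type series}
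\begin{equation}\label{R}
R(x)=\sum_{n=1}^{\infty}\frac{e(P(n)x)}{n^{s}},\qquad x\in\mathbb{R}.
\end{equation}
For $P(n)=n^2$ and $s=2$, its imaginary part is Riemann's function, up to a change of scale. Hardy \cite{Hardy} proved that it has no derivative at any irrational point. Gerver \cite{G70,G71} discovered that it does have one at certain rationals, and he found all of them. The quadratic case is by now very well understood \cite{HT,Jaffard,PV,BV}; in particular, \cite{PV} gives the full weak-asymptotic expansion at each rational point. At the irrationals these works depend on the transformation law of the Jacobi theta function, or on the exact size of quadratic Gauss sums and the strong rational approximations that go with them.

For $k\geq3$ these tools no longer reach the irrationals. The first case is the \emph{cubic Riemann function}
\begin{equation}\label{cubic}
\sum_{n=1}^{\infty}\frac{\sin(2\pi n^{3}x)}{n^{3}}.
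\end{equation}
The aims of this article are:
\begin{enumerate}
\item[\textbf{1.}] To find all points of differentiability of (\ref{cubic}).
\item[\textbf{2.}] To bound the regularity of (\ref{R}) at \emph{every} irrational point, in every degree.
\item[\textbf{3.}] To prove the loss-free estimate for Weyl sums on which the first aim depends.
\end{enumerate}

Let us recall what is known. The rational points were studied by Chamizo and C\'ordoba \cite{CC}, Gerver \cite{G03}, and Chamizo and Ubis \cite{CU07}. The behavior at $a/q$ is decided by the complete sum
\begin{equation}\label{S}
S(a,q)=\sum_{n=1}^{q}e(aP(n)/q).
\end{equation}
For cubic frequencies Gerver also proved non-differentiability at almost every point when $s\leq(\sqrt{97}-1)/4$. Chamizo and Ubis \cite{CU07,CU14} went much further with the H\"older exponents and the spectrum of singularities. When $s\leq k-1/2$, the gaps between the frequencies suffice to rule out a derivative everywhere (Corollary \ref{soft}; see \cite{Luther,CU07} for results of this kind). Beyond that value derivatives do exist at some rationals, so an argument covering all irrationals has to use their arithmetic. We know of no earlier result that covers all irrational points when $s=k\geq3$.

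We solve problem \textbf{1} completely (Corollary \ref{final}):

\smallskip
\emph{The function (\ref{cubic}) is differentiable at $x$ if and only if $x$ is rational and its reduced denominator is exactly divisible by $p^{3j+1}$, for some $j\geq0$ and some prime $p\not\equiv1\pmod 3$.}
\smallskip

As for problem \textbf{2}, we show that for cubic $P$ and irrational $x$ no polynomial approximates $R(x+h)$ to within $o(|h|^{(2s-1)/5})$, even on one side and in mean square. For $k\geq4$ the H\"older exponent at every irrational is at most $(s-1/2)/(k-1+\sigma_k)$, where
\begin{equation}\label{sigma}
\sigma_k=\max\left\{2^{2-k},\ \frac{1}{(k-1)(k-2)}\right\}.
\end{equation}
This determines the set of points of differentiability whenever $s<k-1/2+\sigma_k$. It does not reach $s=k$ when $k\geq4$, and we leave that case open.

The difficulty in problem \textbf{1} is easy to describe. At scale $N^{-3}$ the wavelet transform of $R$ is, after normalization, a smooth cubic Weyl sum of length $N$. We take its mean square over an interval of length $1/(LN^{2})$ next to $x$; local mean squares are also used in \cite{CU14}. The diagonal terms contribute about $N$, and the remaining terms form about $L$ quadratic Weyl sums. If $s=3$, a derivative at $x$ would make the mean square $o(N^{2}/L^{2})$. We therefore have to take $L$ as large as a constant times $\sqrt N$, and the quadratic sums must then be $O(\sqrt N)$ on average. The classical bound $N^{1/2+\varepsilon}$ handles every $s<3$, but at $s=3$ any unbounded loss is fatal.

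This is problem \textbf{3}. The loss comes from counting the divisors of certain integers. Vaughan \cite{V86} reduced it to a power of $\log N$ by means of Hooley's function $\Delta$ \cite{Hooley}. That route cannot remove it, since the mean value of $\Delta$ is unbounded \cite{HaTe}. We count instead the \emph{distinct} integers that occur as divisors, which allows us to discard those with an atypical factorization. The outcome is Theorem \ref{div}, the main new ingredient of the paper. Splitting off a factor in order to return to the range of good distribution goes back to Erd\H{o}s \cite{Erdos}. Discarding the integers that have no prime factor in prescribed intervals is familiar from the work of Matom\"aki and Radziwi\l\l\ \cite{MR}.

\subsection{Outline of Contents}
Section \ref{prel} fixes the notation and lists the classical estimates that we use. Section \ref{abel} reduces lower bounds for the oscillation of $R$ to upper bounds for Weyl sums of degree $k-1$. The theorem on divisors is proved in Section \ref{secdiv} and applied to Weyl sums in Section \ref{secweyl}. Section \ref{irr} contains the results at the irrationals. In Section \ref{rat} we supply a proof of the known behavior at the rationals and deduce the classification. Section \ref{ext} indicates an extension and the limits of the method.

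\section{Notation and Preliminaries}\label{prel}

We write $\|t\|$ for the distance from $t$ to $\mathbb{Z}$, $\tau$ for the divisor function, and $\hat\psi(\xi)=\int\psi(t)e(-t\xi)\,\mathrm{d}t$. The letter $p$ denotes a prime, $N$ is a positive integer, and fractions are in lowest terms. Prime factors are counted without multiplicity.

From now on $P$ has degree $k\geq3$ and leading coefficient $A>0$, and $f$ denotes any one of $R$, $\operatorname{Re}R$, $\operatorname{Im}R$. Thus $f=c_1R+c_2\overline{R}$ with $|c_1|\geq1/2$. Constants in statements about $f$ may depend on $P$ and $s$.

\subsection{Oscillation and the Wavelet Transform}
For a polynomial $Q$ we set
$$
\Omega^{\pm}(x,\eta;Q)=\left(\frac1\eta\int_{\eta}^{2\eta}|f(x\pm h)-Q(\pm h)|^{2}\,\mathrm{d}h\right)^{1/2}.
$$
If $f$ has a finite right (resp.\ left) derivative at $x$, then $\Omega^{+}$ (resp.\ $\Omega^{-}$) is $o(\eta)$ for a suitable linear $Q$.

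Fix a wavelet $\psi\neq0$ such that $\hat\psi$ is smooth, nonnegative, and compactly supported in $(A,2^{k}A)$. All moments of $\psi$ vanish. As in \cite{PV}, the wavelet transform is
$$
\mathcal{W}_{\psi}f(x,y)=\int_{\mathbb{R}} f(x+yt)\overline{\psi(t)}\,\mathrm{d}t .
$$
For large $N$, termwise integration gives
\begin{equation}\label{T}
\mathcal{W}_{\psi}f(x,N^{-k})=c_1N^{-s}T_N(x),\qquad T_N(x)=\sum_{n\geq 1}b_n\,e(P(n)x),
\end{equation}
with $b_n=(n/N)^{-s}\hat\psi(P(n)/N^{k})\geq0$. The sequence $b_n$ is supported in $N<n<2N$, has total variation $O(1)$, and satisfies
\begin{equation}\label{b}
\sum_n b_n\asymp\sum_n b_n^{2}\asymp N.
\end{equation}

\subsection{Weyl Sums}
Define
$$
U_j(\beta,N)=\sup\Big|\sum_{n\in I}e(\beta n^{j}+\rho(n))\Big|,
$$
where $I$ runs over the sets of at most $N$ consecutive integers and $\rho$ over the real polynomials of degree less than $j$. Suppose that $|\beta-a/q|\leq q^{-2}$. Then
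\begin{equation}\label{quad}
U_2(\beta,N)\ll Nq^{-1/2}+q^{1/2}
\end{equation}
with an absolute constant. This classical bound follows by iterating the approximate functional equation of Hardy and Littlewood; see \cite{HL,FJK}. If $k\geq4$ and, in addition, $N\leq q\leq N^{2}$, then
\begin{equation}\label{weyl}
U_{k-1}(\beta,N)\ll_{k,\varepsilon}N^{1-\sigma_k+\varepsilon}.
\end{equation}
The first exponent in (\ref{sigma}) is Weyl's \cite[Lem.~2.4]{Vbook}, and the second comes from Vinogradov's mean value theorem \cite{BDG,Bourgain}.

We shall also use van der Corput's test \cite[Chap.~I.6]{Ten}: if $|\phi''|\asymp\mu$ on an interval of length $O(N)$, then the sum of $e(\phi(n))$ over that interval is $O(N\mu^{1/2}+\mu^{-1/2})$.

\subsection{Multiplicative Estimates}
Besides $\tau(n)\ll_\varepsilon n^{\varepsilon}$, we need Landreau's inequality \cite{Landreau}: for every positive integer $\nu$ there is a positive integer $c=c(\nu)$ such that
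\begin{equation}\label{landreau}
\tau(n)\ll_{\nu}\sum_{m\mid n,\ m\leq n^{1/\nu}}\tau(m)^{c}.
\end{equation}

Let $\Phi_D(z,Z)$ be the number of positive integers $d\leq D$ with no prime factor in $(z,Z]$. For $z\geq2$ and $2\leq Z\leq D$,
\begin{equation}\label{sieve}
\Phi_D(z,Z)\ll D\,\frac{\log z}{\log Z},\qquad \Phi_D(z,D)\ll D\exp\left(-\frac{\log D}{2\log z}\right).
\end{equation}
These are the standard upper bounds for sifted and for smooth integers \cite[Thms.~III.3.5 and III.5.1]{Ten}.

\section{Abelian Results and Local Mean Squares}\label{abel}

Fix a smooth function $\chi\geq0$ with support in $[5/4,7/4]$ and integral $1$. Throughout this section $N$ is large and
\begin{equation}\label{eta}
N^{-1}\leq L\leq N^{1/2},\qquad \eta=\frac{1}{LN^{k-1}} .
\end{equation}
Implied constants do not depend on $x$, $L$ or $Q$, unless this is indicated. We begin with the Abelian estimate.

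\begin{proposition}\label{abelian}
For each fixed polynomial $Q$,
$$
\int|T_N(x\pm\eta u)|^{2}\chi(u)\,\mathrm{d}u\ll N^{2s}\,\Omega^{\pm}(x,\eta;Q)^{2}+o(1)\qquad\text{as }N\to\infty.
$$
\end{proposition}

\begin{proof}
Put $y=N^{-k}$ and $h=\pm\eta u$, with $u\in[5/4,7/4]$. As the moments of $\psi$ vanish,
$$
\mathcal{W}_{\psi}f(x+h,y)=\int\big(f(x+h+yt)-Q(h+yt)\big)\overline{\psi(t)}\,\mathrm{d}t .
$$
We have $\eta/y=N/L\geq N^{1/2}$. Since $f$ is bounded and $\psi$ decreases rapidly, the range $|t|>\eta/(4y)$ contributes $O_Q(N^{-s-1})$. In the remaining range $h+yt\in\pm[\eta,2\eta]$. By Minkowski's inequality, its contribution has norm $\ll\|\psi\|_{L^1}\Omega^{\pm}(x,\eta;Q)$ in $L^{2}(\chi(u)\mathrm{d}u)$. Now use (\ref{T}).
\end{proof}

For an integer $M\geq2$ put
$$
\Sigma_M(x;N,L)=\sum_{1\leq d\leq N}\Big(1+\frac dL\Big)^{-M}U_{k-1}(d\beta,N),\qquad \beta=kAx .
$$

\begin{proposition}\label{ms}
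We have
$$
\int|T_N(x\pm\eta u)|^{2}\chi(u)\,\mathrm{d}u=\sum_n b_n^{2}+O_M\big(\Sigma_M(x;N,L)\big).
$$
\end{proposition}

\begin{proof}
Let $P_d(n)=P(n+d)-P(n)$. On expanding the square, the integral becomes
$$
\sum_n b_n^{2}+2\operatorname{Re}\sum_{1\leq d\leq N}\ \sum_{N<n<2N-d}b_nb_{n+d}\,\hat\chi(\mp\eta P_d(n))\,e(xP_d(n)).
$$
On $[N,2N]$ we have $P'\geq N^{k-1}$ and $P''>0$. Hence $\eta P_d(n)$ increases with $n$ and is at least $d/L$. As $\hat\chi$ is a Schwartz function, the supremum and the total variation of $n\mapsto\hat\chi(\mp\eta P_d(n))$ are $O_M((1+d/L)^{-M})$. The same is true after multiplication by $b_nb_{n+d}$. Finally, $xP_d(n)$ equals $d\beta n^{k-1}$ plus terms of lower degree, so partial summation gives the claim.
\end{proof}

The two propositions and (\ref{b}) yield our criterion for irregularity.

\begin{corollary}\label{crit}
There are constants $c>0$ and $\varepsilon_M>0$ with the following property. Let $x\in\mathbb{R}$, and suppose that $\Sigma_M(x;N,L)\leq \varepsilon_MN$ along a sequence of pairs $(N,L)$ satisfying (\ref{eta}), with $N\to\infty$. Then, for each polynomial $Q$ and both signs,
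$$
\Omega^{\pm}(x,\eta;Q)\geq cN^{1/2-s}
$$
for all but finitely many of these pairs.
\end{corollary}

Its simplest consequence uses no arithmetic.

\begin{corollary}\label{soft}
If $s\leq k-1/2$, then $f$ is nowhere differentiable.
\end{corollary}

\begin{proof}
The trivial bound $U_{k-1}\leq N$ gives $\Sigma_2\ll L^{2}N$. Taking $L$ to be a small constant, we obtain $\Omega^{\pm}\gg\eta^{(s-1/2)/(k-1)}\geq\eta$ along a sequence $\eta\to0$.
\end{proof}

\section{Divisors of Well Distributed Sequences}\label{secdiv}

The next theorem says that a family of about $X$ integers, not concentrated on the multiples of any one number, can have only a small proportion of $[1,D]$ among its divisors when $D/X$ is large. What matters for us is that the proportion depends on $D/X$ alone.

\begin{theorem}\label{div}
Let $C\geq1$, $X\geq1$ and $D\geq2$. Let $\mathcal{A}$ be a finite family of integers in $[1,D^{C}]$ such that
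\begin{equation}\label{typeI}
\#\{n\in\mathcal{A}:\ m\mid n\}\leq\frac Xm+1\qquad\text{for every }m\geq1 .
\end{equation}
Then the number $E$ of positive integers $d\leq D$ that divide at least one member of $\mathcal{A}$ satisfies
$$
E\ll_C D\,(X/D)^{3/10}.
$$
\end{theorem}

Some bound on the size of the members is necessary, as the single integer $\lfloor D\rfloor!$ shows.

Put $K=D/X$. For a subfamily $\mathcal{B}\subseteq\mathcal{A}$, let $E(\mathcal{B})$ be the number of $d\in(X,D]$ that divide some member of $\mathcal{B}$. The hypothesis (\ref{typeI}) gives no useful information for such $d$. We recover it by removing one prime factor from $d$.

\begin{lemma}\label{step}
Let $Y\geq1$ and $Z\geq2$, and let $\mathcal{R}$ be a set of integers in $[1,Y]$. Suppose that each member of $\mathcal{B}$ is divisible by some $r\in\mathcal{R}$ and has at most $J$ prime factors $p\leq Z$. Then
$$
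E(\mathcal{B})\leq\Phi_D(KY,Z)+2JX(1+\log Z)\sum_{r\in\mathcal{R}}\frac{\tau(r)}{r}.
$$
\end{lemma}

\begin{proof}
The first term accounts for the $d$ that have no prime factor in $(KY,Z]$. Any other $d$ counted by $E(\mathcal{B})$ can be written as $d=pm$, with $KY<p\leq Z$ and $X/Z<m\leq X/Y$, and it divides some $n\in\mathcal{B}$. The pair $(n,m)$ leaves at most $J$ possibilities for $p$, and hence for $d$.

In such a pair, $n$ is divisible by the least common multiple $[r,m]$ for some $r\in\mathcal{R}$, and $[r,m]\leq X$. By (\ref{typeI}), the number of pairs is at most
$$
\sum_{r\in\mathcal{R}}\ \sum_{X/Z<m\leq X/Y}\frac{2X}{[r,m]}\leq 2X\sum_{r\in\mathcal{R}}\frac1r\sum_{g\mid r}\ \sum_{X/(gZ)<l\leq X/g}\frac1l ,
$$
where we wrote $g=\gcd(r,m)$ and $m=gl$. The innermost sum is at most $1+\log Z$.
\end{proof}

The lemma is wasteful for members with many small prime factors. Such members are rare, however, and so we can afford to treat them with a larger $Z$. The proof repeats this step until none are left.

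\begin{proof}[Proof of Theorem \ref{div}]
We may assume that $K$, and therefore $D$, exceeds a large constant depending on $C$. Observe that $\#\mathcal{A}\leq2X$.

\emph{Step 1: Large values of $K$.} If $X\leq D^{1/2}$, then
$$
E\leq\sum_{n\in\mathcal{A}}\tau(n)\ll XD^{1/4}\leq XK^{1/2}=DK^{-1/2}.
$$
If $X>D^{1/2}$, we apply (\ref{landreau}) with $\nu=\lceil2C\rceil$. Since $n^{1/\nu}\leq X$, the hypothesis (\ref{typeI}) gives
$$
E\leq\sum_{n\in\mathcal{A}}\tau(n)\ll X\sum_{m\leq X}\frac{\tau(m)^{c}}{m}\ll X(\log D)^{B/2},\qquad B=2^{c+1}.
$$
This is again $O(DK^{-1/2})$ when $K\geq(\log D)^{B}$. We assume from now on that
\begin{equation}\label{Ksmall}
K\leq(\log D)^{B}.
\end{equation}

\emph{Step 2: Partition of $\mathcal{A}$.} Set
$$
u_0=K^{1/3},\qquad u_{j+1}=u_j^{3},\qquad V=\frac{\log D}{(\log\log D)^{3}},
$$
and let $t\geq0$ be the least index with $u_t>V$. Define
$$
Z_j=\exp(u_j),\quad J_j=\lceil20\log u_j\rceil\quad(0\leq j<t),\qquad Z_t=D,\quad J_t=2C\log D .
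$$
Place $n\in\mathcal{A}$ in $\mathcal{B}_j$ if $j$ is the least index for which $n$ has at most $J_j$ prime factors $p\leq Z_j$. As $n\leq D^{C}$, the index $t$ always has this property. Thus $\mathcal{B}_0,\dots,\mathcal{B}_t$ partition $\mathcal{A}$.

Let $\mathcal{R}_0=\{1\}$ and $Y_0=1$. For $1\leq j\leq t$, let $\mathcal{R}_j$ consist of the products of $J_{j-1}$ distinct primes $p\leq Z_{j-1}$, and let $Y_j=Z_{j-1}^{J_{j-1}}$. Every member of $\mathcal{B}_j$ is divisible by an element of $\mathcal{R}_j$. Lemma \ref{step} gives
\begin{equation}\label{total}
E\ll X+\sum_{j=0}^{t}\Phi_D(KY_j,Z_j)+X\sum_{j=0}^{t}w_jJ_j\log Z_j,\qquad w_j=\sum_{r\in\mathcal{R}_j}\frac{\tau(r)}{r}.
\end{equation}
Here $w_0=1$. For $j\geq1$, write $u=u_{j-1}$ and $J=J_{j-1}$. By Mertens' theorem and the inequality $J!\geq (J/\mathrm{e})^{J}$, and because $u$ is large,
\begin{equation}\label{w}
w_j\leq\frac{1}{J!}\Big(\sum_{p\leq \exp u}\frac2p\Big)^{J}\leq\Big(\frac{6\log u}{J}\Big)^{J}\leq \exp(-J)\leq u_{j-1}^{-20}.
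\end{equation}
We also have
\begin{equation}\label{Y}
\log(KY_j)\ll u_{j-1}\log u_{j-1},\qquad 1\leq j\leq t.
\end{equation}

\emph{Step 3: The first sum in (\ref{total}).} By (\ref{sieve}) and (\ref{Y}), the terms with $j<t$ contribute
$$
\ll D\,\frac{\log K}{u_0}+D\sum_{j\geq1}\frac{\log u_{j-1}}{u_{j-1}^{2}}\ll DK^{-1/3}\log K .
$$
Furthermore, $\log(KY_t)\ll\log D/(\log\log D)^{2}$. This follows from (\ref{Y}) and $u_{t-1}\leq V$ if $t\geq1$, and from (\ref{Ksmall}) if $t=0$. The second bound in (\ref{sieve}) and (\ref{Ksmall}) then show that, for some $c'>0$,
$$
\Phi_D(KY_t,D)\ll D\exp\big(-c'(\log\log D)^{2}\big)\ll D/K .
$$

\emph{Step 4: The second sum in (\ref{total}).} Suppose first that $t\geq1$. The term $j=0$ is $O(K^{1/3}\log K)$. By (\ref{w}), a term with $0<j<t$ is $O(u_{j-1}^{-16})$. Since $u_{t-1}>V^{1/3}$, the term $j=t$ is $O(V^{-20/3}\log^{2}D)=O(1)$. The whole sum is thus $O(K^{1/3}\log K)$.

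If $t=0$, there is a single term, of size $O(\log^{2}D)$. In this case $K^{1/3}>V$, whence $\log D\ll K^{1/3}(\log K)^{3}$, and the term is $O(K^{2/3}(\log K)^{6})$.

Since $X=D/K$, we conclude in both cases that
$$
E\ll DK^{-1/3}(\log K)^{6}\ll DK^{-3/10}.\qedhere
$$
\end{proof}

\section{Weyl Sums without Loss}\label{secweyl}

\subsection{Averages of Quadratic Sums}
We first restate (\ref{quad}). For real $\beta$ define
$$
\lambda(\beta)=\min_{v\in\mathbb{Z},\ v\geq1}\ \max\{v/N,\ N\|v\beta\|\}.
$$
Dirichlet's theorem shows that $0<\lambda(\beta)\leq1$.

\begin{lemma}\label{height}
We have $U_2(\beta,N)\ll\sqrt{N/\lambda(\beta)}$.
\end{lemma}

\begin{proof}
Write $\lambda=\lambda(\beta)$. By Dirichlet's theorem there is a fraction $a/q$ with $q\leq2N/\lambda$ and $|q\beta-a|\leq\lambda/(2N)$. Since $N\|q\beta\|<\lambda$, the definition of $\lambda$ forces $q\geq\lambda N$. Both terms of (\ref{quad}) are therefore $O(\sqrt{N/\lambda})$.
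\end{proof}

\begin{theorem}\label{mean}
Let $0<\delta<1$ and $1\leq L\leq N$. Suppose that $|\beta-a/q|\leq3q^{-2}$, where
\begin{equation}\label{range}
N^{1+\delta}\leq q\leq LN^{1-\delta}.
\end{equation}
Then
$$
\sum_{1\leq d\leq L}U_2(d\beta,N)\ll_{\delta}L\sqrt N .
$$
\end{theorem}

\begin{proof}
We may take $N$ large in terms of $\delta$. It is enough to prove that
\begin{equation}\label{tail}
\#\{1\leq d\leq L:\ \lambda(d\beta)\leq\varepsilon\}\ll_{\delta}\varepsilon^{3/5}L,\qquad0<\varepsilon\leq1 .
\end{equation}
Indeed, Lemma \ref{height} then bounds the sum by a constant times
$$
L\sqrt N\sum_{j\geq0}2^{j/2}2^{-3j/5}.
$$

For $g\geq1$, consider the coprime pairs $(n,l)\in\mathbb{Z}^{2}$ with $n\geq1$ that lie in the parallelogram
$$
\Pi_g=\left\{(n,l)\in\mathbb{R}^2:\ 0\leq n\leq\frac{\varepsilon LN}{g},\ \ |n\beta-l|\leq\frac{\varepsilon}{gN}\right\}.
$$
Let $\mathcal{A}_g$ be the family of their first coordinates. Let $E_g$ be the number of positive integers up to $D_g=L/g$ that divide some member of $\mathcal{A}_g$.

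Suppose that $d\leq L$ and $\lambda(d\beta)\leq\varepsilon$. There are integers $v,l$ with $1\leq v\leq\varepsilon N$ and $|dv\beta-l|\leq\varepsilon/N$, and after removing a common factor they are coprime. Put $g=\gcd(dv,l)=\gcd(d,l)$. Then $dv/g$ belongs to $\mathcal{A}_g$ and is divisible by $d/g\leq D_g$. So the left side of (\ref{tail}) is at most $\sum_gE_g$.

We next bound $g$. A coprime pair $(n,l)\in\Pi_g$ with $n\geq1$ either equals $(q,a)$, in which case $g\leq\varepsilon LN/q$, or satisfies
$$
1\leq|na-lq|\leq q|n\beta-l|+\frac{3n}{q}\leq\frac{\varepsilon}{g}\Big(\frac qN+\frac{3LN}{q}\Big).
$$
In view of (\ref{range}), $\mathcal{A}_g$ is empty unless
\begin{equation}\label{g}
g\leq4\varepsilon LN^{-\delta}.
\end{equation}

We claim that $\mathcal{A}_g$ satisfies (\ref{typeI}) with $X_g=4\varepsilon^{2}L/g^{2}$. The pairs with $m\mid n$ are points of the lattice $m\mathbb{Z}\times\mathbb{Z}$ with distinct slopes $l/n$. Order them by slope. Two consecutive points form with the origin a triangle of area at least $m/2$. These triangles have disjoint interiors and lie in the convex set $\Pi_g$, whose area is $X_g/2$. There are thus at most $X_g/m+1$ points, as claimed.

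If $X_g<1$, then $\mathcal{A}_g$ has at most one member. That member is at most $N^{2}$, so $E_g\ll_\delta N^{\delta}$. By (\ref{g}), these $g$ contribute $O_\delta(\varepsilon L)$ in total.

If $X_g\geq1$, then $g\leq2\sqrt L$. Since (\ref{range}) implies $L\geq N^{2\delta}$, we have $D_g\geq N^{\delta}/2$, and the members of $\mathcal{A}_g$ are at most $N^{2}\leq D_g^{4/\delta}$. Theorem \ref{div} gives
$$
E_g\ll_{\delta}\frac Lg\Big(\frac{\varepsilon^{2}}{g}\Big)^{3/10}.
$$
Summing over $g$, we obtain (\ref{tail}).
\end{proof}

\subsection{Weyl's Inequality for Cubic Sums}
The following consequence will not be needed later. Under its hypotheses Weyl's inequality gives $N^{3/4+\varepsilon}$.

\begin{corollary}\label{weylfree}
Let $\delta>0$. If $|\alpha-a/q|\leq q^{-2}$ and $N^{1+\delta}\leq q\leq N^{2-\delta}$, then
$$
\sum_{n=1}^{N}e(\alpha n^{3}+\alpha_2n^{2}+\alpha_1n)\ll_{\delta}N^{3/4},
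$$
uniformly in $\alpha_1,\alpha_2\in\mathbb{R}$.
\end{corollary}

\begin{proof}
The squared modulus of the sum is at most $N+2\sum_{d\leq N}U_2(3d\alpha,N)$. Write $3a/q=a'/q'$, so that $q'\in\{q,q/3\}$ and $|3\alpha-a'/q'|\leq3(q')^{-2}$. For large $N$, Theorem \ref{mean} applies with $L=N$ and with $\delta/2$ in place of $\delta$.
\end{proof}

\section{Pointwise Analysis at the Irrationals}\label{irr}

We can now prove the main theorem of the article.

\begin{theorem}\label{main}
Let $k=3$ and $s>1$. There is $c_0=c_0(P,s)>0$ such that, for every irrational $x$, every polynomial $Q$, and both signs,
$$
\limsup_{\eta\to0^{+}}\ \eta^{-(2s-1)/5}\,\Omega^{\pm}(x,\eta;Q)\geq c_0 .
$$
In particular, if $s\leq3$, then $f$ has no finite one-sided derivative at any irrational point.
\end{theorem}

\begin{proof}
The number $\beta=3Ax$ is irrational, so there are fractions $a/q$ with $|\beta-a/q|\leq q^{-2}$ and $q$ arbitrarily large. Put
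$$
N=\lceil q^{4/5}\rceil,\qquad L=\kappa\sqrt N,
$$
where $\kappa\in(0,1)$ will be chosen below. Once $q$ is large in terms of $\kappa$, we have $L\geq1$ and $N^{6/5}\leq q\leq LN^{4/5}$. Thus Theorem \ref{mean} applies, with $\delta=1/5$, to every length between $L$ and $N$. Consequently,
$$
\Sigma_2(x;N,L)\leq\sum_{j\geq0}4^{1-j}\sum_{1\leq d\leq\min(2^{j}L,N)}U_2(d\beta,N)\ll L\sqrt N=\kappa N,
$$
with an absolute implied constant. Choose $\kappa$ so small that $\Sigma_2\leq \varepsilon_2N$; this choice does not depend on $x$. For $\eta=\kappa^{-1}N^{-5/2}$ and all large $q$, Corollary \ref{crit} gives
$$
\Omega^{\pm}(x,\eta;Q)\geq cN^{1/2-s}=c\,(\kappa\eta)^{(2s-1)/5}.
$$
The last assertion follows because $(2s-1)/5\leq1$ when $s\leq3$.
\end{proof}

In higher degree we do not aim at the endpoint, and the known bounds for Weyl sums suffice.

\begin{theorem}\label{higher}
Let $k\geq4$, $s>1$ and $0<\sigma<\sigma_k$. For every irrational $x$, every polynomial $Q$, and both signs,
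$$
\limsup_{\eta\to0^{+}}\ \eta^{-(s-1/2)/(k-1+\sigma)}\,\Omega^{\pm}(x,\eta;Q)>0 .
$$
In particular, if $s<k-1/2+\sigma_k$, then $f$ has no finite one-sided derivative at any irrational point.
\end{theorem}

\begin{proof}
Let $\beta=kAx$, take $a/q$ with $|\beta-a/q|\leq q^{-2}$ and $q$ large, and put $N=\lceil q^{2/3}\rceil$ and $L=N^{\sigma}$. For $1\leq n\leq N^{5/4}$ we have $n\leq q/2$, and hence
$$
\|n\beta\|\geq\frac1q-\frac n{q^{2}}\geq\frac1{2q}>\frac{1}{N^{2}}.
$$

Let $d\leq N^{1/4}$. Dirichlet's theorem gives a fraction $a'/q'$ with $q'\leq N^{2}$ and $|q'd\beta-a'|\leq N^{-2}$. The preceding inequality, with $n=q'd$, shows that $q'>N$. So (\ref{weyl}) applies to $d\beta$. Using the trivial bound for $d>N^{1/4}$, we find
$$
\Sigma_M(x;N,L)\ll_{\varepsilon} N^{1+\sigma-\sigma_k+\varepsilon}+N^{2-M(1/4-\sigma)} .
$$
Since $\sigma<\sigma_k\leq1/4$, this is $o(N)$ for small $\varepsilon$ and large $M$. Corollary \ref{crit}, with $\eta=N^{-(k-1+\sigma)}$, completes the proof.
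\end{proof}

\section{The Rationals and the Differentiability Theorem}\label{rat}

\subsection{Behavior at the Rationals}
The next proposition is essentially known \cite{CC,G03,CU07}. We prove it in order to cover every polynomial $P$ and all three choices of $f$. Recall the sum $S(a,q)$ from (\ref{S}).

\begin{proposition}\label{rational}
Let $k-1/2<s\leq k+1$. Then $f$ is differentiable at $a/q$ if and only if $S(a,q)=0$.
\end{proposition}

\begin{proof}
Constants may depend on $q$ in this proof. Suppose first that $S(a,q)\neq0$. Partial summation and (\ref{b}) give
$$
|T_N(a/q)|=\frac{|S(a,q)|}{q}\sum_nb_n+O(1)\gg N .
$$
By (\ref{T}), $|\mathcal{W}_{\psi}f(a/q,y)|\gg y^{(s-1)/k}\geq y$ for $y=N^{-k}$. If $f$ were differentiable at $a/q$, then subtracting its tangent line and using dominated convergence would give $\mathcal{W}_{\psi}f(a/q,y)=o(y)$. This is a contradiction.

Suppose now that $S(a,q)=0$. The periodic sequence $e(aP(n)/q)$ is then a linear combination of the sequences $e(jn/q)$ with $1\leq j<q$. Choose a smooth $w$, compactly supported in $(1/2,2)$, such that $\sum_Nw(t/N)=1$ for $t\geq1$, where $N$ runs through $1,2,4,\dots$. We have
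$$
R(a/q+h)=\sum_NR_N(h),\qquad R_N(h)=\sum_n\frac{w(n/N)}{n^{s}}\,e\big(aP(n)/q+hP(n)\big).
$$
Fix $\kappa>0$ so small that $|hP'(t)|\leq1/(2q)$ on $[N/2,2N]$ whenever $|h|\leq\kappa N^{1-k}$.

Let $|h|\leq\kappa N^{1-k}$. Poisson summation expresses $R_N(h)$ and its derivatives through integrals with phases $\xi t+hP(t)$, where $\xi\in q^{-1}\mathbb{Z}\setminus\mathbb{Z}$. The first derivative of such a phase has modulus at least $|\xi|/2$, and the $j$th derivative is $O(N^{1-j})$ for $j\geq2$. Each integration by parts therefore gains a factor $(N|\xi|)^{-1}$, and for every $M$
\begin{equation}\label{small}
|R_N(h)|+|R_N'(h)|+|R_N''(h)|\ll_MN^{-M}.
\end{equation}

If instead $|h|>\kappa N^{1-k}$ and $N$ is large, van der Corput's test with $\mu=|h|N^{k-2}$ and partial summation give
\begin{equation}\label{large}
R_N(h)\ll N^{k/2-s}|h|^{1/2}.
\end{equation}

For small $h\neq0$ we split the sum over $N$ at $(\kappa/|h|)^{1/(k-1)}$. Below this point we use Taylor's formula and (\ref{small}), and above it we use (\ref{large}), noting that $s>k/2$. Completing the sums of $R_N(0)$ and $R_N'(0)$ by means of (\ref{small}), we arrive at
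$$
R(a/q+h)=\sum_NR_N(0)+h\sum_NR_N'(0)+O\big(h^{2}+|h|^{(s-1/2)/(k-1)}\big).
$$
The error is $o(|h|)$ because $s>k-1/2$. So $R$, and with it $f$, is differentiable at $a/q$.
\end{proof}

\subsection{The Set of Points of Differentiability}
Theorems \ref{main} and \ref{higher} and Proposition \ref{rational} together give the classification.

\begin{theorem}\label{class}
Suppose that $k=3$ and $5/2<s\leq3$, or that $k\geq4$ and $k-1/2<s<k-1/2+\sigma_k$. Then each of $R$, $\operatorname{Re}R$ and $\operatorname{Im}R$ is differentiable at $x$ if and only if $x=a/q$ with $S(a,q)=0$.
\end{theorem}

Smaller values of $s$ are covered by Corollary \ref{soft}. For $P(n)=n^{3}$ the condition can be made explicit.

\begin{corollary}\label{final}
Each of the functions
$$
\sum_{n=1}^{\infty}\frac{\sin(2\pi n^{3}x)}{n^{3}},\qquad\sum_{n=1}^{\infty}\frac{\cos(2\pi n^{3}x)}{n^{3}}
$$
is differentiable at $x$ if and only if $x=a/q$ and some prime $p\not\equiv1\pmod3$ occurs in $q$ with an exponent congruent to $1$ modulo $3$.
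\end{corollary}

\begin{proof}
For coprime $q_1,q_2$, the Chinese remainder theorem gives
$$
S(a,q_1q_2)=S(aq_2^{2},q_1)\,S(aq_1^{2},q_2).
$$
So it is enough to treat $q=p^{j}$.

If $j\geq3$, the terms with $p\nmid n$ cancel. This is seen by translating $n$ by multiples of $p^{j-1}$, or of $3^{j-2}$ when $p=3$. Hence $S(a,p^{j})=p^{2}S(a,p^{j-3})$. In the same way $S(a,p^{2})=p$ for $p\neq3$. We also have $S(a,9)=3+6\cos(2\pi a/9)\neq0$ and $S(a,1)=1$.

Finally, the irreducibility of the $p$th cyclotomic polynomial shows that $S(a,p)=0$ exactly when cubing permutes the residues modulo $p$, that is, when $p\not\equiv1\pmod3$.
\end{proof}

\section{Further Extensions}\label{ext}

\subsection{Twisted Series}
Theorems \ref{main} and \ref{higher} hold, with the same constants, for
$$
\sum_{n\geq1}\frac{e(P(n)x+\rho(n))}{n^{s}},
$$
where $\rho$ is any real polynomial of degree less than $k$. The only change occurs in Proposition \ref{ms}, where the phase acquires the term $\rho(n+d)-\rho(n)$. That term has degree at most $k-2$, which the definition of $U_{k-1}$ allows.

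For example,
$$
u(z,t)=\sum_{n\geq1}\frac{\sin\big(2\pi(n^{3}t+nz)\big)}{n^{3}}
$$
is the distributional solution of the Airy equation $4\pi^{2}u_t+u_{zzz}=0$ whose initial datum is a multiple of the periodic cubic Bernoulli function. At every irrational time and at every $z$, it fails to have a finite derivative with respect to $t$.

\subsection{Limits of the Method}
We do not claim that the exponent $(2s-1)/5$ is optimal. Square root behavior of cubic Weyl sums suggests $(2s-1)/6$. To go below $(2s-1)/5$ by our method, one would need the diagonal in Proposition \ref{ms} to dominate for some $L=N^{1/2+\delta}$. A mean square of order $N$ on intervals of that length corresponds to the bound $N^{3/4-\delta/2}$ for $T_N$, that is, to a power saving over Weyl's exponent. In the same way, the case $s=k\geq4$ would call for square root cancellation, on average over $d\leq\sqrt N$, in Weyl sums of degree $k-1$. These questions remain open here.

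\begin{thebibliography}{99}

\bibitem{Bourgain} J. Bourgain, \emph{On the Vinogradov mean value}, Proc. Steklov Inst. Math. 296 (2017), 30--40.

\bibitem{BDG} J. Bourgain, C. Demeter, L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. 184 (2016), 633--682.

\bibitem{BV} F. Broucke, J. Vindas, \emph{The pointwise behavior of Riemann's function}, J. Fractal Geom. 10 (2023), 333--349.

\bibitem{CC} F. Chamizo, A. C\'ordoba, \emph{Differentiability and dimension of some fractal Fourier series}, Adv. Math. 142 (1999), 335--354.

\bibitem{CU07} F. Chamizo, A. Ubis, \emph{Some Fourier series with gaps}, J. Anal. Math. 101 (2007), 179--197.

\bibitem{CU14} F. Chamizo, A. Ubis, \emph{Multifractal behavior of polynomial Fourier series}, Adv. Math. 250 (2014), 1--34.

\bibitem{Erdos} P. Erd\H{o}s, \emph{On the sum $\sum_{k=1}^{x}d(f(k))$}, J. London Math. Soc. 27 (1952), 7--15.

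\bibitem{FJK} H. Fiedler, W. Jurkat, O. K\"orner, \emph{Asymptotic expansions of finite theta series}, Acta Arith. 32 (1977), 129--146.

\bibitem{G70} J. Gerver, \emph{The differentiability of the Riemann function at certain rational multiples of $\pi$}, Amer. J. Math. 92 (1970), 33--55.

\bibitem{G71} J. Gerver, \emph{More on the differentiability of the Riemann function}, Amer. J. Math. 93 (1971), 33--41.

\bibitem{G03} J. Gerver, \emph{On cubic lacunary Fourier series}, Trans. Amer. Math. Soc. 355 (2003), 4297--4347.

\bibitem{HaTe} R. R. Hall, G. Tenenbaum, \emph{Divisors}, Cambridge University Press, 1988.

\bibitem{Hardy} G. H. Hardy, \emph{Weierstrass's non-differentiable function}, Trans. Amer. Math. Soc. 17 (1916), 301--325.

\bibitem{HL} G. H. Hardy, J. E. Littlewood, \emph{Some problems of Diophantine approximation. II}, Acta Math. 37 (1914), 193--239.

\bibitem{HT} M. Holschneider, Ph. Tchamitchian, \emph{Pointwise analysis of Riemann's ``nondifferentiable'' function}, Invent. Math. 105 (1991), 157--175.

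\bibitem{Hooley} C. Hooley, \emph{On a new technique and its applications to the theory of numbers}, Proc. London Math. Soc. 38 (1979), 115--151.

\bibitem{Jaffard} S. Jaffard, \emph{The spectrum of singularities of Riemann's function}, Rev. Mat. Iberoamericana 12 (1996), 441--460.

\bibitem{Landreau} B. Landreau, \emph{A new proof of a theorem of van der Corput}, Bull. London Math. Soc. 21 (1989), 366--368.

\bibitem{Luther} W. Luther, \emph{The differentiability of Fourier gap series and ``Riemann's example'' of a continuous, nondifferentiable function}, J. Approx. Theory 48 (1986), 303--321.

\bibitem{MR} K. Matom\"aki, M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. 183 (2016), 1015--1056.

\bibitem{PV} S. Pilipovi\'c, J. Vindas, \emph{Multidimensional Tauberian theorems for wavelet and non-wavelet transforms}, arXiv preprint, December 2010.

\bibitem{Ten} G. Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}, 3rd ed., American Mathematical Society, 2015.

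\bibitem{V86} R. C. Vaughan, \emph{On Waring's problem for cubes}, J. Reine Angew. Math. 365 (1986), 122--170.

\bibitem{Vbook} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd ed., Cambridge University Press, 1997.

\end{thebibliography}
\end{document}
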